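\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Quasisymmetric Metrics with a Poincar\'e Inequality on Doubling Spaces and Gaussian Estimates of the Associated Heat Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\qs}{\underset{\mathrm{QS}}{\sim}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\Mb}[1]{\mathbb{#1}}
\newcommand{\Mc}[1]{\mathcal{#1}}

\begin{document}
\maketitle

\begin{abstract}
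We prove that every complete, doubling, annularly linearly connected metric space is quasisymmetric to a geodesic space which carries a doubling measure and supports a $2$-Poincar\'e inequality. In particular, after a quasisymmetric change of metric it carries a diffusion with two-sided Gaussian heat kernel estimates. We assume no self-similarity, symmetry or bound on the dimension. The theorem applies to the Sierpi\'nski carpet, the Menger sponge and every connected boundary of a hyperbolic group without local cut points.
\end{abstract}

\tableofcontents

\section{Introduction}
A quasisymmetric change of metric keeps the shapes of balls and forgets their sizes, so it can greatly improve the analysis on a space. In this paper we show that, under a connectivity assumption alone, such a change produces a Poincar\'e inequality, and with it the first-order calculus of Heinonen and Koskela~\cite{HK} and Cheeger~\cite{Che}.

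\begin{defi}[Quasisymmetry]
For metrics $d,\rho$ on a set $X$, we write $d\qs\rho$ if some homeomorphism $\theta$ of $[0,\infty)$ satisfies
\[\rho(x,y)/\rho(x,z)\le\theta\bigl(d(x,y)/d(x,z)\bigr)\quad\text{whenever }x\ne z.\]
\end{defi}

\begin{defi}[Poincar\'e inequality]
Let $\mu$ be a doubling measure on $(X,\rho)$, that is, $0<\mu(2B)\le C\mu(B)<\infty$ for all balls $B$. We say $(X,\rho,\mu)$ supports a $2$-Poincar\'e inequality if there is $C\ge1$ such that
\[\frac1{\mu(B)}\int_B|\varphi-\varphi_B|\,d\mu\le Cr\Bigl(\frac1{\mu(CB)}\int_{CB}g^2\,d\mu\Bigr)^{1/2}\]
for every ball $B$ of radius $r$, every continuous $\varphi$ and every upper gradient $g$ of $\varphi$. Here $\varphi_B$ is the mean of $\varphi$ over $B$.
\end{defi}

Good metrics in a quasisymmetry class have been sought from two directions.

The first starts from a given energy. Kigami~\cite{Kig12} found quasisymmetric metrics adapted to the heat kernels of resistance forms. Sasaya~\cite{Sas}, whose paper is our starting point, did so on graphs and used the result to compare the spectral dimension with the Ahlfors regular conformal dimension. The estimates obtained in this way are sub-Gaussian. Kajino and Murugan~\cite{KM} showed that changes of metric and measure bring the walk dimension arbitrarily close to the Gaussian value $2$. For the standard energies, this value is attained on the Sierpi\'nski gasket~\cite{Kig08}, but not on the Vicsek set or on higher-dimensional gaskets~\cite{KM}.

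The second direction starts from the metric alone and asks for an Ahlfors regular metric with a Poincar\'e inequality, especially on boundaries of hyperbolic groups~\cite{BK,Kle}. Such a metric has to attain the Ahlfors regular conformal dimension~\cite{KL}, and it need not exist (see~\cite{AE}, for example). The fractal spaces known to support a Poincar\'e inequality have a special structure, or were built for that purpose~\cite{BP,Laa,MTW,CK,KS,CE}.

We prescribe only the quasisymmetry class, and ask the measure to be doubling. Recall that a metric space is \emph{doubling} if each ball is covered by boundedly many balls of half the radius. We use the following quantitative form of the absence of local cut points, taken from Mackay~\cite{Mac10}.

\begin{defi}[Annular linear connectivity]
A connected metric space $(X,d)$ with more than one point is annularly linearly connected if there is $\lambda\ge1$ such that, for all $p\in X$ and $r>0$, any two points of $\{r\le d(p,\cdot)\le2r\}$ are joined by an arc in $\{r/\lambda\le d(p,\cdot)\le2\lambda r\}$.
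\end{defi}

Our main result is the following.

\begin{thm}\label{main}
Let $(X,d)$ be complete, doubling and annularly linearly connected. Then there exist a geodesic metric $\rho$ with $d\qs\rho$ and a doubling measure $\mu$ such that $(X,\rho,\mu)$ supports a $2$-Poincar\'e inequality.
\end{thm}

\begin{cor}\label{heat}
For these $\rho$ and $\mu$, there is a strongly local regular Dirichlet form on $L^2(X,\mu)$ whose heat kernel satisfies
\[\frac{C^{-1}e^{-C\rho(x,y)^2/t}}{\mu(B_\rho(x,\sqrt t))}\le p_t(x,y)\le\frac{Ce^{-\rho(x,y)^2/(Ct)}}{\mu(B_\rho(x,\sqrt t))}\qquad(x,y\in X,\ t>0).\]
\end{cor}

Theorem \ref{main} is a first-order counterpart of the existence of doubling measures on complete doubling spaces~\cite{VK,LS}. It covers every hyperbolic group whose boundary is connected and has no local cut points. To the best of our knowledge it is new even for the standard Sierpi\'nski carpet. The doubling assumption is necessary. The theorem becomes false if we assume only linear connectivity, or if we require $\mu$ to be Ahlfors regular (see Section 5).

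We construct an energy together with a single function $h$, harmonic away from a discrete set. The $\rho$-diameter of a ball is comparable to the oscillation of $h$ on it, and $\mu$ is the energy measure of $h$. That a good measure should be the energy measure of one function is an idea found in~\cite{KM,MS}, and spaces organized by one height function appear in~\cite{Laa,CK,KS}. The difficulty is to achieve this inside a prescribed space. The function $h$ must be nowhere nearly constant, its level sets must not be shortcuts, and the errors made at different scales must not accumulate. We refine electrical networks using conductances of very high contrast. A random perturbation rules out cancellation in Kirchhoff's formula, which settles the first two points. Exact conservation of current settles the third.

The paper is organized as follows. Section 2 fixes notation and introduces the approximating graphs. Section 3, the core of the paper, refines a network by one scale. In Section 4 we pass to the limit and prove Theorem \ref{main} and Corollary \ref{heat}. Section 5 contains examples, and Section 6 constructs the graphs of Section 2.

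\section{Notation and approximating graphs}
Except in Section 5, $(X,d)$ is as in Theorem \ref{main}. Such a space is \emph{linearly connected}: after enlarging $\lambda$, any $x,y$ are joined by an arc of diameter at most $\lambda d(x,y)$ (see~\cite{Mac10}).

\subsection{Basic notation}
\begin{itemize}
\item Balls $B(x,r)$ and diameters refer to $d$. We write $\osc$ for the supremum minus the infimum.
\item $C$ denotes constants which depend only on $X$ and may change from line to line. The constants $C_D$ also depend on $D$.
\item Two edges are adjacent, $e\sim e'$, if they share a vertex. If the vertices are points of $X$, we locate an edge at one of its ends.
\item A flow is an antisymmetric function $j$ on oriented edges, and $\dv j(u)=\sum_vj(u,v)$. A path is identified with the unit flow along it. For conductances $c$, the energy of $j$ is $\sum_ej(e)^2/c(e)$, and $c(u)=\sum_vc(uv)$.
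\end{itemize}
We use four standard facts. See~\cite{LP} for the first two.
\begin{itemize}
\item[(F1)] In a finite network with a set of roots meeting every component, the harmonic extension of values given on the roots is
\[v\mapsto Z^{-1}\sum_Fc(F)\cdot(\text{value at the root of the tree of $F$ containing }v).\]
Here $F$ runs over the spanning forests with one root in each tree, $c(F)=\prod_{e\in F}c(e)$ and $Z=\sum_Fc(F)$. Adding an edge of conductance $t$ multiplies $Z$ by $1+t\Mc R$, where $\Mc R$ is the previous resistance between its ends, with all roots identified.
\item[(F2)] Let $v,o$ lie in a finite set $\Omega$. The probability that the random walk from $v$ leaves $\Omega$ before hitting $o$ is at most the total conductance of the edges leaving $\Omega$, times the resistance of any path from $v$ to $o$ in $\Omega$. (No edge carries more than the total current.)
\item[(F3)] If $uu'$ is an edge of a finite $2$-connected graph, the vertices can be ordered from $u$ to $u'$ so that all initial and final segments are connected~\cite{LEC}.
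\item[(F4)] If finitely many events have probability at most $1/(4n)$, and each is independent of the family of all but $n$ of the others, then with positive probability none occurs~\cite{EL}.
\end{itemize}

\subsection{Approximating graphs}
We need graphs which approximate $X$ and are also drawn in $X$ without crossings. Property (G3) below says that they are fat minors of $X$ in the sense of~\cite{GP}.

\begin{prop}\label{graphs}
There are $\eta,r_0>0$ such that for every $r\le r_0$ (every $r>0$ if $X$ is unbounded) there is a graph $G(r)=(V,E)$, with $V\subseteq X$ and $\#V\ge3$, satisfying the following.
\begin{itemize}
\item[\rm(G1)] Every point of $X$ is within $r$ of $V$, and adjacent vertices are within $r$ of each other.
\item[\rm(G2)] If $u,v,w\in V$ are distinct and $d(u,v)\le Dr$, then $u$ and $v$ are joined by a path of at most $C_D$ edges which avoids $w$.
\item[\rm(G3)] There are continua $I_v\ni v$ $(v\in V)$ and $J_e$ $(e\in E)$ of diameter at most $r$ such that $J_e$ meets $I_v$ if $v\in e$, and all other pairs of these sets are at distance at least $\eta r$.
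\end{itemize}
\end{prop}

The proof is in Section 6. By (G3) and doubling, a ball of radius $Dr$ contains at most $C_D$ vertices. By (G2), each continuum $Y$ has a \emph{hull} in $G(r)$: a connected subgraph which contains all vertices within $2r$ of $Y$ and lies within $Cr$ of $Y$.

\section{Refinement of networks}
We choose parameters $a,A_1,T,L,\kappa$ in this order, and put $A=70a$. The numbers $a\ge1$ and $A_1$ depend only on $X$. Then $T$ is large, $L$ is larger, and $\kappa>0$ is small. Since $\kappa$ comes last, factors depending on $T$ and $L$ can be absorbed into any fixed power of $\kappa$, and we do so without comment. Constants $K$ may depend on all the parameters, but not on the scale or the network.

\subsection{Statement of the refinement theorem}
\begin{defi}[Admissible network]
An admissible network at scale $r$ consists of conductances $c:E\to(0,\infty)$ and a nonconstant function $h:V\to\Mb R$ on $G(r)$ such that
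\begin{itemize}
\item[(A1)] $c(e)\ge\kappa^{30}c(e')$ if $e\sim e'$,
\item[(A2)] $|h(u)-h(u')|\ge\kappa^{A_1}|h(u)-h(w)|$ if $uw\in E$ and $0<d(u,u')\le Ar$.
\end{itemize}
The \emph{drop}, \emph{current} and \emph{mass} of an edge $uv$ are
\[|h(v)-h(u)|,\quad i(u,v)=c(uv)(h(v)-h(u)),\quad m(uv)=c(uv)(h(v)-h(u))^2.\]
We put $\omega(x)=\osc_{V\cap B(x,Ar)}h$ and, for $t:E\to\Mb R$,
\[\|t\|^2=\sum_et(e)^2m(e),\qquad \Mc D(t)^2=\sum_e\sum_{e'\sim e}(t(e)-t(e'))^2m(e).\]
\end{defi}

Thus $\|t\|^2$ is the energy of the flow $ti$. All drops are positive. In a ball of radius $Dr$, the conductances agree up to a factor $\kappa^{C_D}$. The same is true of the values of $\omega$ together with the differences $|h(u)-h(u')|$, $0<d(u,u')\le Ar$.

\begin{thm}\label{refine}
Every admissible network $(c,h)$ at scale $r$ has a refinement. This consists of an admissible network $(c',h')$ on $G(r')=(V',E')$, where $r'=r/L$, an injection $o:V\to V'$ and a map $\pi:E'\to E$ which move points by at most $Cr$, and a linear map $\Lambda:\Mb R^E\to\Mb R^{E'}$, with the following properties.
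\begin{itemize}
\item[\rm(R1)] $h'\circ o=h$, $\ K^{-1}\le c'/(c\circ\pi)\le K$ and $K^{-1}\omega\le\omega'\le(1-K^{-1})\omega$. If $v\in V'$ and $P\in V$ lie in $B(x,2r)$, then $|h'(v)-h(P)|\le2\omega(x)$.
\item[\rm(R2)] If $v,v'\in V'$ and $4ar\le d(v,v')\le Ar$, then some $P\in V\cap B(v,2ar)$ satisfies
\[|h(P)-h'(v')|\le3|h'(v)-h'(v')|+\kappa^{2T/3}\omega(v).\]
\item[\rm(R3)] The divergence of $(\Lambda t)i'$ equals $\dv(ti)(P)$ at $o(P)$ and vanishes outside $o(V)$. Moreover,
\[|\Lambda t(f)-t(\pi f)|\le K\osc_{B(f,Cr)}t\quad(f\in E'),\qquad \Mc D'(\Lambda t)\le\tfrac12\Mc D(t).\]
\end{itemize}
\end{thm}

The rest of this section proves the theorem. Vertices and edges of $G(r)$ are written $P,Q$ and $e$. Those of $G(r')$ are written $u,v,w,z$ and $f$, and $\dist$ is the graph distance of $G(r')$.

\subsection{The skeleton and the conductances}
\begin{lem}\label{skel}
There are $a\ge1$ and $\eta_1>0$ depending only on $X$, and $M=M(T)$, such that for large $L$ there exist $2$-connected subgraphs $H_P$ of $G(r')$ $(P\in V)$ and points $z_e$ within $Cr$ of $e$ $(e\in E)$ with the following properties.
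\begin{enumerate}
\item $H_P\subseteq B(P,ar/5)$, $\dist(H_P,H_Q)\ge2T$ if $P\ne Q$, and $\delta(v):=\dist(v,\bigcup_PH_P)\le M$ for all $v\in V'$.
\item The balls $B(z_e,2\eta_1r)$ are disjoint, and $B(z_e,2\eta_1r)$ misses $H_P$ unless $P\in e$.
\item For $e=PQ$ there is a path $u_0,\dots,u_n$ in $B(z_e,Mr')$ with $\dist(u_j,H_P)=j$ and $\dist(u_j,H_Q)=n-j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r''=M_0r'$, where $M_0$ is large depending on $T$, and take hulls in $G(r'')$ of the sets $I_P,J_e$ of $G(r)$. We label the vertices of $G(r'')$ by elements of $V$.

The hull of $I_P$ gets the label $P$. For $e=PQ$, the hull of $J_e$ contains a simple path between the hulls of $I_P$ and $I_Q$ whose interior avoids both. Some vertex $z_e$ of this path is at distance at least $\eta r/3$ from both hulls. Label the path by $P$ up to $z_e$, and by $Q$ afterwards.

To \emph{spread} labels in a connected subgraph means to give, repeatedly, an unlabelled vertex the label of a labelled neighbour in that subgraph. If $\eta_1$ is small, linear connectivity gives a connected subgraph in $B(z_e,\eta r/10)$ containing all vertices of $B(z_e,3\eta_1r)$. Spread labels there; only $P$ and $Q$ occur. Next, for each $P$ take a connected subgraph of diameter at most $Cr$ containing all vertices of $B(P,2r)$. Divide these subgraphs into $C$ disjoint families, and spread labels in one family after another. Now every vertex is labelled, and the vertices labelled $P$ form a connected set within $Cr$ of $P$.

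Let $Y_P$ be the union of the continua which (G3), applied to $G(r'')$, attaches to the vertices labelled $P$ and to the edges between them. The sets $Y_P$ are continua at mutual distance at least $\eta r''$, and their union is $r''$-dense. Take a hull of $Y_P$ in $G(r')$. For any two adjacent edges $uw,wv$ of the hull, add a simple path from $u$ to $v$ avoiding $w$, as in (G2). Any two such edges then lie on a cycle, so the resulting graph $H_P$ is $2$-connected. It lies within $Cr'$ of $Y_P$, and (1) and (2) follow.

Near $z_e$ there is a path from $H_P$ to $H_Q$ whose length is bounded in terms of $M_0$. As long as a shorter such path meets it, pass to that one. The final path satisfies (3).
\end{proof}

We call the path in (3) the \emph{cable} of $e$, and $B(z_e,\eta_1r)$ the \emph{zone} of $e$. With $q=\lfloor(n-1)/2\rfloor$, the edge $e^*=u_qu_{q+1}$ is the \emph{crossing edge} of $e$. All other edges of $G(r')$ are \emph{ordinary}. Removing $e^*$ splits the cable into two halves. Let $\Sigma_P$ be $H_P$ together with the half cables attached to it. The \emph{skeleton} $\Sigma$ is the union of all the $H_P$ and all the cables. Choose a \emph{root} $o(P)\in H_P$ which is not on a cable.

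Partition $V'$ into \emph{basins} $\Omega_P\supseteq\Sigma_P$, putting each vertex outside $\Sigma$ in the basin of a neighbour with smaller $\delta$. Then $\Omega_P$ is connected, $\Omega_P\subseteq B(P,ar/4)$, and $\delta=\dist(\cdot,H_P)$ on $\Omega_P$. An \emph{interface edge} is one joining different basins. The zone of $PQ$ meets only the basins $\Omega_P$ and $\Omega_Q$.

Write $c(e)=\kappa^{-b_e}$. By (A1) and a partition of unity, there is $b:X\to\Mb R$ with $|b(x)-b_e|\le C_D$ if $d(x,e)\le Dr$, and $|b(x)-b(y)|\le Cd(x,y)/r$ if $d(x,y)\le r$. So $b$ changes by at most $C/L$ along an edge of $G(r')$. Define $s$ on $\Sigma_P$ by
\[s(z)=\begin{cases}b(P)+T&\text{on }H_P,\\ \min\{b(P)+T,\ b_e+4\dist(z,e^*)\}&\text{on the half cable of }e,\end{cases}\]
and put
\[\ell(v)=\max\Bigl\{b(v)-4\delta(v),\ \max_{z\in\Sigma}\bigl(s(z)-8\dist(v,z)\bigr)\Bigr\}\qquad(v\in V').\]

\begin{lem}\label{level}\hspace{0pt}
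\begin{enumerate}
\item $\ell$ is $8$-Lipschitz for $\dist$, $\ell=s$ on $\Sigma$, and $-4M\le\ell-b\le T+C$. Each $v\notin\Sigma$ has a neighbour $w$ with $\ell(w)\ge\ell(v)+3$.
\item If $v$ is at least $\sqrt L$ steps from every cable, then
\[|\ell(v)-b(v)-\max\{-4\delta(v),\,T-8\delta(v)\}|\le C.\]
\item Let $v$ be an end of an interface edge. If $v$ is as in (2), then $\ell(v)\le b(v)-3T$. If $v$ is in the zone of $e$, then $\ell(v)\le b_e+4$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $s$ is $4$-Lipschitz for $\dist$. For two points of one cable, or of a cable and an adjoining $H_P$, this follows from Lemma \ref{skel}(3). Any other two points, not in the same $H_P$, are at least $2T$ steps apart, and $-C\le s-b\le T+C$. Also $b-4\delta\le s$ on $\Sigma$. Hence $\ell=s$ on $\Sigma$. The rest of (1), and (2), follow from the definition of $\ell$, since $M\ll\sqrt L$.

In (3) we have $\delta(v)\ge T-1$, which gives the first bound. For the second, only the terms with $z$ on the cable of $e=PQ$ remain to be considered. The function $\dist(\cdot,H_P)-\dist(\cdot,H_Q)$ is $2$-Lipschitz. Its absolute value is at most $2$ at $v$ and at least $2\dist(z,e^*)$ at $z$. So $\dist(v,z)\ge\dist(z,e^*)-1$, and $s(z)-8\dist(v,z)\le b_e+4$.
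\end{proof}

Let $N_0=N_0(L)$ bound the sizes of the basins, and let $\epsilon=1/(100N_0)$. Given numbers $\xi_f\in[0,\epsilon]$, with $\xi_f=0$ on crossing edges, define for $f=uv$
\[c^0(f)=\begin{cases}\kappa^{-\max\{\ell(u),\ell(v)\}-\xi_f}&\text{if $f$ is an edge of }\Sigma,\\ \kappa^{20-\max\{\ell(u),\ell(v)\}-\xi_f}&\text{otherwise.}\end{cases}\]
Then $c^0(e^*)=c(e)$, and adjacent conductances have ratio at most $\kappa^{-29}$. Until Subsection 3.5, $G(r')$ carries the conductances $c^0$.

\subsection{Locality of the harmonic extension}
Run the random walk on $G(r')$ until it hits a root, and denote this root by $o(\mathbf P)$. The estimates of this subsection hold for every choice of $\xi$.

\begin{lem}\label{walk}
For the walk started at $v$, each of the following events has probability at most $\kappa^{T-C}$.
\begin{enumerate}
\item The walk leaves $B(v,2ar/3)$.
\item $\mathbf P\notin e$, if $v$ is in the zone of $e$.
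\item $\mathbf P\ne P$, if $v\in\Omega_P$ is at least $2\sqrt L$ steps from every cable and $\ell(v)\ge b(v)-T-9$.
\end{enumerate}
Moreover, $\Mb P_v(\mathbf P\ne P)\le\kappa^2$ if $v\in\Omega_P$ is an end of a crossing edge.
\end{lem}

\begin{proof}
Let $\Sigma_P^+=\{z\in\Sigma_P\mid s(z)\ge b(P)+T-4\}$. The edges leaving $\Omega_P$ have conductance at most $\kappa^{-b(P)-C}$ by Lemma \ref{level}(3). By (F2), the walk from a point of $\Sigma_P^+$ leaves $\Omega_P$ with probability at most $\kappa^{T-C}$.

Outside $\bigcup_P\Sigma_P^+$, a step increases $\ell$ by at least $1$ with probability at least $1-C\kappa$. Off $\Sigma$ this follows from Lemma \ref{level}(1). On a half cable, the walk moves towards $H_P$ with probability at least $1-C\kappa^3$. No step decreases $\ell$ by more than $8$. Let $R=100(M+T)$. By the bounds on $\ell-b$, if the walk avoids $\bigcup_P\Sigma^+_P$ for $R$ steps, then at least $R/10$ of them fail to increase $\ell$ by $1$. This has probability at most $2^R(C\kappa)^{R/10}\le\kappa^T$. Since $R\ll\sqrt L$, (1) and (2) follow.

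In (3), the walk is at $w$ at a given time with probability at most $c^0(w)/c^0(v)$, by reversibility. By Lemma \ref{level}(3), it therefore reaches an interface edge within $R$ steps with probability at most $\kappa^{2T-C}$. This proves (3). Finally, from an end of a crossing edge the walk climbs straight to $\Sigma_P^+$ with probability at least $1-CT\kappa^3$.
\end{proof}

Define $h'(v)=\Mb E_v[h(\mathbf P)]$. To see that this converges, divide the walk into stages, each of which ends on leaving the ball of radius $2ar/3$ about its starting point. At least $j$ stages are completed with probability at most $\kappa^{(T-C)j}$. If exactly $j$ are completed and $P$ is within $Cr$ of $v$, then $|h(\mathbf P)-h(P)|\le\kappa^{-C(j+1)}\omega(v)$. Hence, for every event $\Mc A$,
\begin{equation}\label{tail}
\Mb E_v\bigl[|h(\mathbf P)-h(P)|;\Mc A\bigr]\le\kappa^{-C}\bigl(\Mb P_v(\Mc A)+\kappa^T\bigr)\omega(v).
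\end{equation}
The function $h'$ is harmonic off the roots, and $h'\circ o=h$. Let $i^0$ be its current for $c^0$.

Let $U_k(v)$ be the union of the basins containing a point reachable from $v$ by $k$ jumps of length at most $ar$. Let $h_{v,k}$ be the harmonic extension of the root values in the finite network induced on $U_k(v)$, and let $Z_{v,k}$ be as in (F1). For a starting point $u$ within $Ar'$ of $v$, the walks in $U_k(v)$ and in $G(r')$ agree during the first $k$ stages. The same summation therefore gives
\begin{equation}\label{trunc}
|h'(u)-h_{v,k}(u)|\le\kappa^{(T-C)k}\omega(v)\qquad\text{if }d(u,v)\le Ar'.
\end{equation}

\subsection{Choice of the perturbation}
Fix $k$ large, depending on $T$ and $L$ but not on $\kappa$. Write a polynomial in the conductances of the ordinary edges as a sum of terms with distinct monomials. We call it \emph{dominated} at $\xi$ if the absolute value of one term is at least three times the sum of those of the others. Its absolute value is then at least half the sum of the absolute values of all its terms.

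\begin{lem}\label{generic}
There is a choice of $\xi$ at which all of the following are dominated:
\begin{enumerate}
\item $Z_{u,k}\cdot(h_{u,k}(u)-h_{u,k}(u'))$, for $0<d(u,u')\le Ar'$;
\item $Z_{v,1}$ and $Z_{v,1}\cdot(h_{v,1}(v)-h_{v',1}(v'))$, for $4ar\le d(v,v')\le Ar$, as polynomials in the variables of $U_1(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the $\xi_f$ independent and uniform in $[0,\epsilon]$. In (2), $U_1(v)$ and $U_1(v')$ are disjoint, so we may condition on $h_{v',1}(v')$. By (F1), each polynomial is affine in each variable and has at most $n=n(T,L)$ terms. The ratio of two nonzero terms is $\kappa^{\pm\xi_f}$ times a factor independent of $\xi_f$, for some $f$. Its absolute value lies in $[1/(3n),3n]$ with probability at most $2\log(3n)/(\epsilon\log(1/\kappa))$.

So the probability that a given polynomial is not dominated tends to $0$ uniformly as $\kappa\to0$. Each of these events shares variables with a number of others which is bounded in terms of $T$ and $L$. Now apply (F4). If there are infinitely many events, use also that domination is a closed condition on a compact product space.
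\end{proof}

We fix such a $\xi$.

\begin{lem}\label{forest}
Consider $U_k(v)$ or $U_1(v)$, and let $F_0$ be a forest in {\rm(F1)} of maximal weight. A forest containing a crossing edge has weight at most $\kappa^4c^0(F_0)$. Moreover, $F_0$ contains a spanning tree of each $\Sigma_P$ in this set.
\end{lem}

\begin{proof}
Identify the roots, so that the forests become spanning trees. A crossing edge lies on a cycle in $\Sigma$ whose other edges are heavier by a factor at least $\kappa^{-4}$. It can be exchanged for one of them, which proves the first claim.

Suppose $F_0$ contains a path between distinct $z,z'\in\Sigma$ which uses no edge of $\Sigma$, and let $s(z)\le s(z')$. Its edge at $z$ has conductance at most $\kappa^{11-s(z)}$. But $z$ and $z'$ are joined in $\bigcup_P\Sigma_P$, through the roots, by edges of conductance at least $\kappa^{-s(z)}$. An exchange contradicts maximality, and the second claim follows.
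\end{proof}

\begin{proof}[Proof of {\rm(R2)}]
Work in $U_1(v)$. The forest $F_0$ has only ordinary edges, so no other forest has the same monomial. By Lemma \ref{forest} it gives the largest term of $Z_{v,1}$, so $Z_{v,1}\le\frac43c^0(F_0)$. Let $o(P)$ be the root of $v$ in $F_0$, and let $y=h_{v',1}(v')$. Then $c^0(F_0)(h(P)-y)$ is a term of $Z_{v,1}(h_{v,1}(v)-y)$. Hence $|h(P)-y|\le3|h_{v,1}(v)-y|$, and \eqref{trunc} gives (R2).
\end{proof}

\begin{lem}\label{current}
Let $P\in e$, and let $f$ be an edge of $H_P$ or of the half cable of $e$ at $P$. Then $|i^0(f)|\ge\kappa^{1/10}|i(e)|$.
\end{lem}

\begin{proof}
Let $f=uu'$ and work in $U_k(u)$. Replace the spanning tree of $\Sigma_P$ in $F_0$ by two trees which together span $\Sigma_P$ and separate $u$ from $u'$. Let $S$ be the one without the root. The forests with exactly these ordinary edges arise by adding one crossing edge with an end in $S$. So the coefficient of this monomial in Lemma \ref{generic}(1) is $\pm I(S)$, where $I(S)$ is the sum of $i(P,Q)$ over those $PQ$ whose crossing edge has an end in $S$.

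If $f$ is on the half cable, simply delete $f$; then $|I(S)|=|i(e)|$.

If $f$ is in $H_P$, order $H_P$ from $u$ to $u'$ by (F3). Put the charge $i(P,Q)$ at the vertex where the cable of $PQ$ is attached, and minus the total at the root. The partial sums begin and end at $0$, and one of their increments has size $|i(e)|$. So some splitting into an initial and a final segment, each taken with its half cables, has $|I(S)|\ge|i(e)|/2$.

The conductances in $H_P$ agree up to a factor $\kappa^\epsilon$. In both cases the monomial is therefore at least $\kappa^{\epsilon N_0}c^0(F_0)/c^0(f)$. Also $Z_{u,k}/c^0(F_0)$ is bounded in terms of $T$ and $L$. Domination gives
\[c^0(f)|h_{u,k}(u)-h_{u,k}(u')|\ge2\kappa^{1/10}|i(e)|,\]
and \eqref{trunc} finishes the proof, since $k$ is large.
\end{proof}

\begin{lem}\label{graded}
For a constant $A_1$ depending only on $X$, the function $h'$ satisfies {\rm(A2)} at scale $r'$. Moreover, $\omega'\ge K^{-1}\omega$.
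\end{lem}

\begin{proof}
Let $uw$ be an ordinary edge, $t=c^0(uw)$, $0<d(u,u')\le Ar'$ and $\phi=h_{u,k}$. We first show
\begin{equation}\label{uc}
|\phi(u)-\phi(u')|\ge\kappa^{C_1}|\phi(u)-\phi(w)|.
\end{equation}
The constants in this step come only from (G2) and the ratio $\kappa^{-29}$, so $C_1$ does not depend on $A_1$.

Delete $uw$ from $U_k(u)$, and let $\phi_0$ be the new harmonic extension. In the same network with the roots identified, let $g$ be the potential of the unit current from $w$ to $u$, with $g(u)=0$. Put $\Mc R=g(w)$. Then
\[\phi=\phi_0-t(\phi(w)-\phi(u))\,g+\text{constant}.\]
By (F1), the terms of the polynomial in Lemma \ref{generic}(1) which do not contain $t$ add up to $Z_{u,k}(\phi_0(u)-\phi_0(u'))/(1+t\Mc R)$. Domination gives $|\phi_0(u)-\phi_0(u')|\le2(1+t\Mc R)|\phi(u)-\phi(u')|$. Therefore
\[t\,g(u')\,|\phi(w)-\phi(u)|\le(3+2t\Mc R)|\phi(u)-\phi(u')|.\]
The edge $uw$ has a bypass of bounded length by (G2), and one of its ends is not a root. Hence $\kappa^C\le t\Mc R\le\kappa^{-C}$, and it remains to show $g(u')\ge\kappa^Cg(w)$.

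Take a simple path of bounded length from $u'$ to $w$ avoiding $u$, and let $y,y'$ be consecutive on it. Note that $g\ge0$. If $y$ is not a root, harmonicity gives $c^0(yy')g(y')\le c^0(y)g(y)$. If $y$ is a root, then $u$ is not, because roots are $2T$ steps apart. In that case, if $g(y')>g(y)$, all the current entering $\{g\le g(y)\}\setminus\{u\}$ leaves it through edges at $u$. So $c^0(yy')(g(y')-g(y))\le c^0(u)g(y)$. In every case $g(y')\le\kappa^{-C}g(y)$, which proves \eqref{uc}.

By \eqref{trunc}, inequality \eqref{uc} holds for $h'$ up to an additive error $\kappa^k\omega(u)$. The edges of $H_P$ have drop at least $\kappa^{T+C}\omega(P)$ by Lemma \ref{current}, and $\Omega_P$ is connected by ordinary edges. If $k$ is large enough, induction along paths shows that every edge meeting $\Omega_P$ has drop at least $\kappa^{T+C+(C_1+1)N_0}\omega(P)$. This gives $\omega'\ge K^{-1}\omega$. It also lets us absorb the error, so \eqref{uc} holds for $h'$ with exponent $C_1+1$.

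Finally, a crossing edge $uw$ has a bypass of boundedly many ordinary edges. Its drop is thus at most $\kappa^{-C(C_1+1)}$ times that of an ordinary edge at $u$, with $C$ again independent of $A_1$. This determines $A_1$.
\end{proof}

\subsection{Conservation of current}
Call an interface edge \emph{stray} if it does not have both ends in one zone. Orient each stray edge $f$, say from $\Omega_P$ to $\Omega_Q$, and choose a path $\gamma_f$ of bounded length from $P$ to $Q$ in $G(r)$. By Lemma \ref{level}(3) and \eqref{tail},
\begin{equation}\label{stray}
|i^0(f)|\le\kappa^{3T-C}|i(e)|\qquad\text{for $e$ within $Cr$ of }f.
\end{equation}

For $e=PQ$, let $J(e)$ be the total current $i^0$ from $\Omega_P$ to $\Omega_Q$ inside the zone of $e$. By Lemma \ref{walk} and \eqref{tail}, all drops in the zone are at most $2|h(P)-h(Q)|$. Also the values of $h'$ at the ends of $e^*$ are within $2\kappa^2|h(P)-h(Q)|$ of $h(P)$ and $h(Q)$. The other interface edges of the zone have conductance at most $\kappa^{15}c(e)$. Hence $|J(e)-i(e)|\le\kappa|i(e)|$, and
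\[\tilde\imath=J+\sum_{f\text{ stray}}i^0(f)\gamma_f\quad\text{satisfies}\quad|\tilde\imath(e)-i(e)|\le2\kappa|i(e)|.\]
Summing over $\Omega_P$ shows $\dv i^0(o(P))=\dv\tilde\imath(P)$.

For $e=PQ$, let $\Gamma_e$ be a simple path from $o(P)$ to $o(Q)$ through $H_P$, the cable of $e$ and $H_Q$. Define
\[i'=i^0+\sum_e\bigl(i(e)-\tilde\imath(e)\bigr)\Gamma_e.\]
Then $\dv i'$ equals $\dv i(P)$ at $o(P)$ and vanishes elsewhere. By Lemma \ref{current} and the estimate on $e^*$, we have $|i'-i^0|\le|i^0|/2$ on every edge. Put $c'=c^0i'/i^0$. Then $(c',h')$ is admissible, and its current is $i'$.

\begin{proof}[Proof of {\rm(R1)}]
The bounds on $c'$ follow from Lemma \ref{level}(1), and the lower bound on $\omega'$ from Lemma \ref{graded}. Truncate $h$ to the interval spanned by its values on $V\cap B(x,Ar)$. By Lemma \ref{walk}(1) and \eqref{tail}, this changes $h'$ on $B(x,2r)$ by at most $\kappa^{T-C}\omega(x)$. The last claim of (R1) follows.

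Any $v,v'\in V'\cap B(x,Ar')$ are joined by a path of bounded length, which contains at most one root. With probability at least $\kappa^C$, the walk from $v$ follows it to $v'$ or to that root, and likewise from $v'$. So the two laws of $\mathbf P$ have common mass at least $\kappa^C$. Hence $\omega'(x)\le(1-\kappa^C+\kappa^{T-C})\omega(x)$, and $T$ is large.
\end{proof}

\begin{proof}[Proof of {\rm(R3)}]
Choose an edge $e_P$ at each $P$. Put $\pi f=e$ if both ends of $f$ are in the zone of $e$. Otherwise put $\pi f=e_P$, where $\Omega_P$ contains an end of $f$. Call $v$ a \emph{seam} vertex if $\pi$ is not constant on the edges at $v$. Such a vertex is at least $L/C$ steps from every cable. We claim
\begin{equation}\label{seam}
m'(f)\le\kappa^{T-C}m(\pi f)\qquad\text{for every edge $f$ at a seam vertex }v.
\end{equation}
If $\ell(v)\le b(v)-T$, then $c'(f)\le\kappa^{T-C}c(\pi f)$ and the drop is at most $\kappa^{-C}\omega(v)$. Otherwise $f$ is not an interface edge, and Lemma \ref{walk}(3) applies to both its ends. The drop is then at most $\kappa^{T-C}\omega(v)$, while $c'(f)\le\kappa^{-T-C}c(\pi f)$. This proves \eqref{seam}.

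Given $t$, we correct the flow $(t\circ\pi)i'$ in two steps. Write $O_P=\osc_{B(P,Cr)}t$.

Off the roots, the divergence of this flow is supported on seam vertices. At such a vertex $v\in\Omega_P$ it is at most $O_P\sum_{f\ni v}|i'(f)|$ in absolute value. Transfer it to $o(P)$ along a shortest path in $\Omega_P$ to $H_P$, followed by a path in $H_P$. By Lemma \ref{level}(2), the conductances on this route are at least $\kappa^Cc'(v)$. By \eqref{seam}, the flow $j_1$ so added has energy at most $\kappa^{T-C}m(e_P)O_P^2$ in $\Omega_P$.

The divergence now sits at the roots, and at $o(P)$ it equals the net flow of $(t\circ\pi)i'$ out of $\Omega_P$. The current $i'$ across the interface inside the zone of $e$ is $i(e)-\sum_fi^0(f)\gamma_f(e)$, and $i'=i^0$ on stray edges. So this net flow is $\dv(ti+j)(P)$, where
\[j(e)=\sum_{f\text{ stray}}i^0(f)\bigl(t(\pi f)-t(e)\bigr)\gamma_f(e).\]
Let $j_2=-\sum_ej(e)\Gamma_e$. The conductances on $\Gamma_e$ are at least $c(e)/2$. By \eqref{stray}, $j_2$ also has energy at most $\kappa^{T-C}m(e_P)O_P^2$ on the edges meeting $\Omega_P$.

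Define $\Lambda t=t\circ\pi+(j_1+j_2)/i'$. This is linear in $t$, and $(\Lambda t)i'$ has the required divergence. The pointwise bound follows from the energy bounds, since $m'\ge K^{-1}m\circ\pi$. Adjacent masses $m'$ agree up to a factor $\kappa^C$, and only seam vertices contribute to $\Mc D'(t\circ\pi)$. Hence
\begin{align*}
\Mc D'(\Lambda t)^2&\le2\Mc D'(t\circ\pi)^2+\kappa^{-C}\sum_f\frac{(j_1+j_2)(f)^2}{c'(f)}\\
&\le\kappa^{T-C}\sum_Pm(e_P)O_P^2\le\kappa^{T-C}\Mc D(t)^2.
\end{align*}
This proves (R3), and completes the proof of Theorem \ref{refine}.
\end{proof}

\section{Construction of the metric and the measure}
The parameters are now fixed. We write $\asymp$ for comparability up to a constant $K$. Let $r_n=r_0L^{-n}$ and $G(r_n)=(V_n,E_n)$, where $n\ge0$ if $X$ is bounded and $n\in\Mb Z$ otherwise.

An admissible network exists at every scale. Indeed, take $c\equiv1$, and let $h$ be a colouring by $\{1,\dots,C\}$ in which distinct vertices within $Ar$ get different colours. If $X$ is bounded, we start from this network at scale $r_0$. Theorem \ref{refine} gives networks $(c_n,h_n)$, each refining the previous one.

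If $X$ is unbounded, we start at scale $r_{-n_0}$. We normalize so that a fixed edge of $E_0$ has conductance $1$ and end values $0$ and $1$, and take a diagonal limit as $n_0\to\infty$. By (A1), (A2) and (R1)--(R3), all the data, including the coefficients of $\Lambda$, are locally bounded, and these conditions pass to the limit.

Let $v_n(x)$ be a vertex of $V_n$ nearest to $x$, chosen measurably, and let $M_n(x)$ be the mass of an edge at $v_n(x)$. Both $\omega_n(x)$ and $M_n(x)$ change by a bounded factor when $n$ changes by $1$, or when $x$ moves by a bounded multiple of $r_n$. By passing to a coarser scale and back, we get
\begin{equation}\label{poly}
M_n(y)\le K(1+d(x,y)/r_n)^KM_n(x).
\end{equation}
Summation by parts, (R3) and $h_{n+1}\circ o=h_n$ give, for finitely supported $t$,
\begin{equation}\label{mass}
\sum_f\Lambda t(f)\,m_{n+1}(f)=-\sum_Ph_n(P)\dv(ti_n)(P)=\sum_et(e)\,m_n(e).
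\end{equation}

\subsection{The measure and the resistance estimate}
Let $\mu_n$ be the measure which puts the mass $m_n(e)$ at the location of each $e\in E_n$.

\begin{lem}\label{measure}
We have $\mu_N(B(x,r_n))\le KM_n(x)$ for $N\ge n$. A subsequence of $(\mu_N)$ converges vaguely to a doubling measure $\mu$ with $\mu(B(x,r_n))\asymp M_n(x)$.
\end{lem}

\begin{proof}
By \eqref{mass} and the pointwise bound in (R3),
\[\Bigl|\int\psi\,d\mu_{k+1}-\int\psi\,d\mu_k\Bigr|\le K\int\osc_{B(y,Cr_k)}\psi\ d\mu_k(y)\]
for compactly supported $\psi$. By \eqref{poly}, this extends to $\psi=\exp(-d(x,\cdot)/(Sr_n))$, where $S\ge1$. For $k\ge n$ the right side is then at most $KS^{-1}L^{n-k}\int\psi\,d\mu_k$. If $S$ is a large constant, it follows that
\[\int\psi\,d\mu_N\asymp\int\psi\,d\mu_n\asymp M_n(x)\qquad(N\ge n).\]
This gives the upper bound. By that bound and \eqref{poly}, there is a constant $D$ such that at least half of $\int\psi\,d\mu_N$ comes from $B(x,Dr_n)$. So $\mu_N(B(x,Dr_n))\ge K^{-1}M_n(x)$. The assertions on $\mu$ follow, because $M_{n+1}\asymp M_n$.
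\end{proof}

\begin{lem}\label{flow}
For $e=PQ\in E_n$ and $N\ge n$, there is a unit flow in $G(r_N)$ from $o^{N-n}(P)$ to $o^{N-n}(Q)$, supported in $B(P,Cr_n)$, with energy at most $K/c_n(e)$.
\end{lem}

\begin{proof}
By (R3), $\|\Lambda t\|\le\|t\circ\pi\|+K\Mc D(t)$. Applying (R3) and \eqref{mass} to $t^2$, and then the Cauchy--Schwarz inequality, gives $\|t\circ\pi\|^2\le\|t\|^2+K\|t\|\Mc D(t)$. Hence
\[\|\Lambda t\|\le\|t\|+K\Mc D(t),\qquad\Mc D(\Lambda t)\le\tfrac12\Mc D(t),\]
where each quantity is taken at its own scale. So $\|\Lambda^{N-n}t\|\le\|t\|+2K\Mc D(t)\le K\|t\|$, uniformly in $N$. Choose $t$ so that $ti_n$ is the unit flow along $e$. By (R3), $(\Lambda^{N-n}t)i_N$ is the required flow.
\end{proof}

\subsection{The metric}
By (R1), $\omega_n(x)$ decays geometrically and $h(x)=\lim_{n\to\infty}h_n(v_n(x))$ exists. Moreover, $|h(x)-h_n(v_n(x))|\le K\omega_n(x)$. For a continuous path $\gamma$ in $X$, let $\len_N(\gamma)$ be the sum of $\omega_N(v)$ over the $v\in V_N$ within $r_N$ of $\gamma$. The next lemma says that there are no shortcuts, even along level sets of $h$.

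\begin{lem}\label{long}
If $N\ge n$, $x\in\gamma$ and $\diam\gamma\ge32ar_n$, then $\len_N(\gamma)\ge K^{-1}\omega_n(x)$.
\end{lem}

\begin{proof}
Fix $N$. Let
\[\gap_k(x)=\min\{|h_k(P)-h(x)|\mid P\in V_k\cap B(x,3ar_k)\},\]
and let $\sigma_k(x)$ be the least difference of $h_k$ between distinct vertices in $B(x,35ar_k)$. By (A2), and because $T$ is large,
\begin{equation}\label{sigma}
\sigma_k(x)/4\ge\kappa^{T/2}\omega_k(y)\qquad\text{for }y\in B(x,Ar_k).
\end{equation}
Any two of the vertices $v_N(x)$, $x\in\gamma$, are joined by a chain of distinct such vertices with steps at most $3r_N$. So there is $K_0$, independent of $N$, such that $\osc_\gamma h$ and $\sup_\gamma\gap_N$ are at most $K_0\len_N(\gamma)$. Put $K_1=100K_0$. We prove the following by downward induction on $k\le N$.
\begin{itemize}
\item[(a$_k$)] If $\diam\gamma=12ar_k$, $\gap_k\ge g$ on $\gamma$, and $g\ge\kappa^{T/2}\omega_k(y)$ for some $y\in\gamma$, then $\len_N(\gamma)\ge g/K_1$.
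\item[(b$_k$)] If $\diam\gamma=32ar_k$ and $x\in\gamma$, then $\len_N(\gamma)\ge\sigma_k(x)/(4K_1)$.
\end{itemize}
Statement (a$_N$) holds by the choice of $K_0$, and (b$_n$) implies the lemma.

\emph{(a$_k$) implies (b$_k$).} Let $\sigma=\sigma_k(x)$. We may assume $\osc_\gamma h<\sigma/4$. At most one vertex $P\in B(x,35ar_k)$ has $|h_k(P)-h(x)|<\sigma/2$. Some subpath of diameter $12ar_k$ stays at distance at least $4ar_k$ from it. On this subpath $\gap_k\ge\sigma/4$, and (a$_k$) applies by \eqref{sigma}.

\emph{(a$_{k+1}$) and (b$_{k+1}$) imply (a$_k$).} We may assume $\osc_\gamma h<g/100$. Fix $\alpha\in h(\gamma)$, and let $W$ be the set of $v\in V_{k+1}$ within $r_k$ of $\gamma$ such that $|h_{k+1}(v)-\alpha|<g/10$. If $v,v'\in W$ had $d(v,v')\ge4ar_k$, then (R2) would give
\[g-\frac g{100}-\frac g{10}\le|h_k(P)-h_{k+1}(v')|\le\frac{3g}5+\kappa^{T/6-C}g,\]
which is false. So $\diam W\le4ar_k$, and some subpath of diameter $r_k$ stays at distance at least $r_k$ from $W$. On it, $\gap_{k+1}\ge g/20$.

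This subpath contains at least $L/C$ subpaths $\gamma_j$ of diameter $32ar_{k+1}$, at mutual distance more than $2r_{k+1}$. Take $x_j\in\gamma_j$. If $g/20\ge\sigma_{k+1}(x_j)/4$, apply (a$_{k+1}$) to a part of $\gamma_j$, using \eqref{sigma}. Otherwise apply (b$_{k+1}$). In both cases $\len_N(\gamma_j)\ge g/(20K_1)$. Since $L$ is large, summing over $j$ gives (a$_k$).
\end{proof}

\begin{prop}\label{metric}
There is a geodesic metric $\rho$ with $d\qs\rho$ such that $\rho(x,y)\asymp\omega_n(x)$ whenever $d(x,y)\asymp r_n$.
\end{prop}

\begin{proof}
Give each edge of $G(r_N)$ its drop as length, and let $\rho_N(x,y)$ be the resulting distance between $v_N(x)$ and $v_N(y)$.

Decompose the flow $j$ of Lemma \ref{flow} into paths and cycles. One of the paths has length at most
\[\sum_{uv\in E_N}|j(u,v)||h_N(u)-h_N(v)|\le\Bigl(\frac K{c_n(e)}\,\mu_N(B(P,Cr_n))\Bigr)^{1/2}\le K\omega_n(P).\]
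The vertices $o(v_k(x))$ and $v_{k+1}(x)$ are joined by at most $K$ edges of $E_{k+1}$. Summing over $n\le k<N$ shows that $v_N(x)$ is within distance $K\omega_n(x)$ of $o^{N-n}(v_n(x))$. Hence $\rho_N(x,y)\le K\omega_n(x)$ if $N\ge n$ and $d(x,y)$ is at most a fixed multiple of $r_n$.

Conversely, replace each edge of a path in $G(r_N)$ by an arc of diameter at most $\lambda r_N$. For the resulting path, $\len_N$ is at most $K$ times the length of the original one. By Lemma \ref{long}, $\rho_N(x,y)\ge K^{-1}\omega_n(x)$ if $N\ge n$ and $d(x,y)\ge34ar_n$.

Therefore a subsequence of $(\rho_N)$ converges locally uniformly to a metric $\rho$ with the stated estimate. Since $K^{-1}\le\omega_{n+1}/\omega_n\le1-K^{-1}$, this estimate gives $d\qs\rho$. In particular $\rho$ is complete. Approximate midpoints for $\rho_N$ stay in a compact set and accumulate at midpoints for $\rho$, so $\rho$ is geodesic.
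\end{proof}

\subsection{The Poincar\'e inequality}
\begin{proof}[Proof of Theorem \ref{main}]
Since $d\qs\rho$, the measure $\mu$ is doubling for $\rho$. By Keith's theorem~\cite[Theorem 2]{Kei}, on a complete space with a doubling measure it suffices to verify the Poincar\'e inequality for Lipschitz $\varphi$ and continuous upper gradients $g$.

As $\rho$ is geodesic, Proposition \ref{metric} gives
\[|\varphi(u)-\varphi(v)|\le K|h_N(u)-h_N(v)|\sup_{B(u,Kr_N)}g\qquad(uv\in E_N).\]
For $P\in V_k$ let $P^*=\lim_{N\to\infty}o^{N-k}(P)$. Then $d(P,P^*)\le Cr_k$ and $o(P)^*=P^*$. Pair the increments of $\varphi$ with the flow of Lemma \ref{flow}, apply the Cauchy--Schwarz inequality, and let $N\to\infty$ along the subsequence of Lemma \ref{measure}. We obtain
\begin{equation}\label{two}
|\varphi(P^*)-\varphi(Q^*)|^2\le K\frac{\omega_k(P)^2}{\mu(B(P,r_k))}\int_{B(P,Cr_k)}g^2\,d\mu\qquad(PQ\in E_k).
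\end{equation}

Let $\varphi_k(x)=\varphi(v_k(x)^*)$, so that $\varphi_k\to\varphi$ locally uniformly. Fix $B=B(x_0,r_n)$ and $k\ge n$. Apply \eqref{two} along a path of bounded length from $o(v_k(x))$ to $v_{k+1}(x)$, and integrate over $x\in B$. By Fubini's theorem and (R1),
\[\|\varphi_{k+1}-\varphi_k\|_{L^2(B)}\le K(1-K^{-1})^{k-n}\omega_n(x_0)\|g\|_{L^2(KB)}.\]
In the same way, $\|\varphi_n-\varphi_n(x_0)\|_{L^2(B)}\le K\omega_n(x_0)\|g\|_{L^2(KB)}$. Summing over $k$ gives
\[\int_B|\varphi-\varphi_B|^2\,d\mu\le K\omega_n(x_0)^2\int_{KB}g^2\,d\mu.\]
If $X$ is bounded, the same proof works for $B=X$ and $n=0$. By Proposition \ref{metric} and doubling, this is the Poincar\'e inequality for $\rho$-balls.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heat}]
On a complete space with a doubling measure and a $2$-Poincar\'e inequality, Cheeger's differential~\cite{Che} defines a strongly local regular Dirichlet form. Its energy density is comparable to the square of the minimal weak upper gradient, and its intrinsic metric is bi-Lipschitz to the given one (see~\cite{KRS}). For such a form, doubling and the Poincar\'e inequality imply the Gaussian bounds by Sturm's theorem~\cite{Stu}.
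\end{proof}

\section{Examples}
\begin{ex}[Carpets and sponges]
The standard Sierpi\'nski carpet and the Menger sponge are compact, doubling and annularly linearly connected. So each is quasisymmetric to a space with a $2$-Poincar\'e inequality. The diffusion of Corollary \ref{heat} is constructed together with the metric, and we make no assertion about the usual Brownian motion on these sets.
\end{ex}

\begin{ex}[Hyperbolic groups]
The boundary of a hyperbolic group, with a visual metric, is compact and doubling. If it is nonempty, connected and without local cut points, then it is annularly linearly connected~\cite[proof of Corollary 1.2]{Mac10}. So Theorem \ref{main} and Corollary \ref{heat} apply, whatever the topological dimension of the boundary.
\end{ex}

The next two examples show the limits of the theorem.

\begin{ex}[Linear connectivity is not enough]
The Vicsek set is doubling and linearly connected. In any geodesic metric quasisymmetric to the Euclidean one it is a metric tree, and its diagonal $I$ is porous. So $\mu(I)=0$ for every doubling measure $\mu$. The nearest point projection to $I$, followed by the arc length parameter, is a nonconstant Lipschitz function with upper gradient $\mathbf 1_I$. Hence no Poincar\'e inequality holds.
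\end{ex}

\begin{ex}[Ahlfors regularity cannot be required]
The product of two Sierpi\'nski carpets satisfies the assumptions of Theorem \ref{main}. It does not attain its Ahlfors regular conformal dimension~\cite[Theorem 1.1]{AE}, whereas a complete Ahlfors regular space with a Poincar\'e inequality does~\cite{KL}. So $\mu$ cannot be Ahlfors regular in this case.
\end{ex}

\begin{rem}
The proof gives no useful bound on the volume growth exponents of $\mu$. We do not know how close they can be brought to the Ahlfors regular conformal dimension, or whether a $1$-Poincar\'e inequality can always be achieved.
\end{rem}

\section{Proof of Proposition \ref{graphs}}
We use Mackay's form of a theorem of Tukia~\cite[Theorem 1.1]{Mac08}. In a complete, doubling, linearly connected space, the $t$-neighbourhood of any arc contains an arc $\gamma$ with the same ends such that
\begin{equation}\label{quasi}
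\diam\gamma[y,y']\le Cd(y,y')\qquad\text{whenever }y,y'\in\gamma,\ d(y,y')\le t/C.
\end{equation}

Rescale so that $r=1$; then $\diam X$ is as large as we wish. It suffices to prove (G1) and (G3) with upper bounds $C$ in place of $1$, since we can rescale again. Let $V$ be a maximal $1$-separated set. Colour the pairs $x,x'\in V$ with $0<d(x,x')\le3$ by $n_*\le C$ colours, so that distinct pairs of one colour are more than $20\lambda$ apart.

\textbf{Step 1. Islands and bridges.} We start with islands $I_v=\{v\}$ and no bridges, and treat the colours in turn. Put $\lambda_1=3\lambda^2$. At each stage we keep the following properties, for a constant $\eta>0$ depending only on $X$ and the stage.
\begin{itemize}
\item The islands are continua of diameter at most $C$. Each bridge is an arc meeting two islands. All other pairs of islands and bridges are at distance at least $\eta$.
\item Each bridge $J$ has a point $z_J$ and a radius $s_J\in[\eta,1/\lambda_1]$ with $J\subseteq B(z_J,s_J/10)$. The balls $B(z_J,\lambda_1s_J)$ are disjoint and miss $V$.
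\end{itemize}

Let $x,x'$ be a pair of the current colour, and join them by an arc of diameter at most $3\lambda$. For each old bridge $J$, replace the part between the first and last visits to $\overline B(z_J,\lambda s_J)$ by an arc in $\{s_J\le d(z_J,\cdot)\le2\lambda^2s_J\}$. Extract an arc, and straighten it by \eqref{quasi} with $t=\eta/2$. We obtain an arc $\gamma$ from $x$ to $x'$ which avoids all the balls $B(z_J,s_J/2)$. The arcs of different pairs of this colour are more than $1$ apart.

Choose constants $s'\ll s\ll\eta$. Let $v_0=x$. Given $v_{j-1}\ne x'$, let $\gamma_j$ be the subarc which starts at the last point of $\gamma$ within $s$ of $I_{v_{j-1}}$ and ends at the next point within $s$ of an island. Call this island $I_{v_j}$. The $v_j$ are distinct, so we reach $x'$ after at most $C$ steps. Each $\gamma_j$ is at distance at least $s$ from all the islands, and contains a point $z$ at distance at least $\eta/3$ from both its ends.

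Take a subarc of $\gamma_j$ of diameter $s'$ containing $z$ as a new bridge. Add the two remaining parts of $\gamma_j$ to $I_{v_{j-1}}$ and $I_{v_j}$ respectively, attaching them by arcs of diameter at most $\lambda s$ at the ends of $\gamma_j$. The diameter of each island grows by at most $C$ in this stage.

We check the separation. A subarc of $\gamma$ between parts given to different islands contains a new bridge, so these parts are $s'/C$ apart by \eqref{quasi}. A subarc has diameter at least $\eta/4$ if it joins
\begin{itemize}
\item an end of some $\gamma_j$ to a new bridge, or to a part given to another island; or
\item a new bridge to another one, or to a part given to a non-incident island.
\end{itemize}
So these pairs are $\eta/C$ apart, which also takes care of the attaching arcs. All the new sets avoid the old balls $B(z_J,s_J/3)$, and stay at distance at least $s$ from the old islands to which they are not attached.

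Finally, divide each old radius $s_J$ by $4\lambda_1$, and give each new bridge the point $z$ and the radius $s/(4\lambda_1)$. The enlarged balls are again disjoint and miss $V$. If $s'<s(4\lambda_1)^{-n_*-1}/10$, each bridge stays inside $B(z_J,s_J/10)$ at all later stages. This completes the induction.

Join two vertices by an edge if their islands share a bridge, and keep one bridge for each edge. The resulting graph $G$ satisfies (G1) and (G3). Vertices at distance at most $3$ are joined by at most $C$ edges, so every arc in $X$ is followed within distance $C$ by a path in $G$.

\textbf{Step 2. Removal of cut vertices.} Apply annular linear connectivity to successive annuli about a vertex $w$. We get $C_2$ such that any two vertices with distance from $w$ in $[C_2,D]$ are joined by at most $C_D$ edges avoiding $w$. So all the components of $G-w$ but one lie in $B(w,C_2)$. Call these components \emph{small}, and delete every vertex that lies in a small component for some $w$.

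Let $S$ be a small component which is maximal under inclusion, with cut vertex $w$. Then $w$ is not deleted. Indeed, suppose $w$ lies in a small component $S'$ with cut vertex $w'$. If $w'\notin S$ then $S\subsetneq S'$, and if $w'\in S$ then $G\setminus S\subseteq S'$; both are impossible. Hence the remaining vertices are $C$-dense. A simple path between remaining vertices never enters a small component.

Let $u,v,w$ be distinct remaining vertices with $d(u,v)\le D$. By linear connectivity, $u$ and $v$ are joined by at most $C_D$ edges, and this path avoids $w$ unless $d(u,w)\le C_D$. In that case note that $u$ and $v$ lie in the large component of $G-w$. From each of them, follow a simple path in $G-w$ until it is first at distance at least $C_2$ from $w$. These paths have bounded length, and their ends are joined by at most $C_D$ edges avoiding $w$. Extracting a simple path gives (G2). \qed

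\end{document}
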